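\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem*{remark}{Remark}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Disc}{Disc}
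\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Quartic Fields with Resolvent in a Given Pencil]
{Quartic Fields and $2$-Selmer Groups with Cubic Resolvent in a Given Pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k_t$ run through the cubic fields given by the fibers of an arbitrary rational
function of degree three over $\Q$. We prove that $|\Cl(k_t)[2]|$ has bounded
average when $t$ is ordered by height. This allows us to sum the Dirichlet series of
Cohen and Thorne over $t$, and to count asymptotically the quartic fields whose cubic
resolvent is one of the $k_t$. It also shows that $2$-Selmer groups have bounded
average size on every elliptic surface over $\PP^1_\Q$ with conductor of degree four and
component groups of odd order. Examples are the universal curve with a point of order
five, and the family of curves $3$-congruent to any given elliptic curve.
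All the results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

For a cubic field $k$, write $\FF(k)$ for the set of $A_4$ or $S_4$-quartic fields $K$, up to
isomorphism, with cubic resolvent $k$, and define $f(K)>0$ by $\Disc(K)=\Disc(k)f(K)^2$.
Put $a(k)=3$ for cyclic $k$ and $a(k)=1$ for noncyclic $k$. Cohen and Thorne
\cite[Theorem 1.4]{CT} proved that
\begin{equation}\label{eqn_ct}
\frac1{a(k)}+\sum_{K\in\FF(k)}\frac1{f(K)^s}
=\frac1{2^{r_2(k)}}\Bigg(\frac{D_k(s)}{a(k)}+\sum_{L\in\LL_2(k)}D_L(s)\Bigg)\;,
\end{equation}
where $\LL_2(k)$ is a finite set of fields $L\in\FF(k)$ with $f(L)\mid 8$, and
$$D_k(s)=M_1(s)\prod_{p\ne2}\Big(1+\frac{\omega_k(p)}{p^s}\Big)\;,\qquad
D_L(s)=M_{2,L}(s)\prod_{p\ne2}\Big(1+\frac{\omega_L(p)}{p^s}\Big)\;.$$
Here $\omega_k(p)=3,1,1,0,0$ when $p$ has splitting type $(111),(21),(1^21),(3),(1^3)$ in $k$.
We have $|\omega_L(p)|\le3$, and for unramified $p$ the number of primes of degree one above $p$ in
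$L$ is $\omega_L(p)+1$. The factors at $2$ come from a finite list of polynomials in $2^{-s}$,
and $M_1$ has nonnegative coefficients and depends only on $k\otimes\Q_2$. Finally
\begin{equation}\label{eqn_l2}
|\LL_2(k)|<2\,|\Cl(k)[2]|
\end{equation}
by \cite[Proposition 6.4]{CT}.

To sum \eqref{eqn_ct} over a family of resolvents one must therefore control $|\Cl(k)[2]|$ in
that family. For the family of all cubic fields its average was found by Bhargava \cite{Bh}.
We consider much thinner families, which depend on a single rational parameter.

\begin{definition}\label{def_pencil}
A \emph{pencil} is a family $F_t=t_1F_1+t_2F_2$, where $F_1,F_2$ are integral binary cubic forms
with $\Res(F_1,F_2)\ne0$. We represent $t\in\PP^1(\Q)$ by coprime integers, and set
$|t|=\max(|t_1|,|t_2|)$. Let $\TT(R)$ be the set of $t$ with $|t|\le R$ for which $F_t$ is
irreducible. For such $t$, let $k_t$ be the cubic field defined by $F_t$, and let $\OO_t\subset k_t$ be the
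order attached to the primitive part of $F_t$.
\end{definition}

Thus the $k_t$ are the fibers of $\phi=(F_2:-F_1)$, which is an arbitrary map
$\PP^1\to\PP^1$ of degree three. Since $|\phi(\xi)|\asymp|\xi|^3$, only $O(R^{2/3})$ of the $F_t$ with $|t|\le R$ are
reducible. Hence $|\TT(R)|\asymp R^2$, while the discriminants $\Disc(F_t)$ are of size up to $R^4$.
Throughout the paper, implied constants may depend on the pencil and on $\eps$.

We prove three theorems, of which the first is the basis for the other two.

\begin{theorem}\label{thm_main} For every pencil we have
$$\sum_{t\in\TT(R)}|\Cl(k_t)[2]|\le\sum_{t\in\TT(R)}|\Pic(\OO_t)[2]|\ll R^2\;.$$
\end{theorem}

\begin{theorem}\label{thm_count} For every pencil, the number of pairs $(t,K)$ with $F_t$ irreducible,
$K\in\FF(k_t)$, and $|t|^2f(K)\le X$ is asymptotic to $cX\log X$, where
$$c=\frac{3\nu_\infty}{\pi^2a}\prod_p\Big(1-\frac1p\Big)\nu_p>0\;.$$
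Here $a=3$ if $\Disc(F_t)$ is a square in $\Q[t_1,t_2]$, and $a=1$ otherwise.
The number $\nu_p$ is the mean, over primitive $t\in\Z_p^2$, of the $p$-Euler factor of
$D_{k_t}(s)$ at $s=1$. The number $\nu_\infty$ is the integral over $[-1,1]^2$ of the function equal to $1$ where
$\Disc(F_t)>0$ and to $1/2$ elsewhere.
\end{theorem}

\begin{theorem}\label{thm_selmer} Let $E$ be an elliptic curve over $\Q(t)$. Suppose that its singular
fibers over $\overline\Q$ consist of $n_1$ fibers of types $\mathrm{I}_n$ with $n$ odd and $n_2$ fibers of types
$\mathrm{II},\mathrm{IV},\mathrm{IV}^*,\mathrm{II}^*$, where $n_1+2n_2=4$. Then, summing over the
smooth fibers,
$$\sum_{|t|\le R}|\Sel_2(E_t/\Q)|\ll R^2\;.$$
In particular the average rank of $E_t(\Q)$ is bounded, and the proportion of fibers of rank at
least $r$ is $O(2^{-r})$.
\end{theorem}

\begin{remarks}\hfill
\begin{itemize}
\item The bound of Theorem \ref{thm_main} is of the correct order. The best earlier bound known to us
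for a general pencil is $O(R^{3.114})$. It comes from the estimate
$|\Cl(k)[2]|\ll|\Disc(k)|^{0.2785}$ of Bhargava, Shankar, Taniguchi, Thorne, Tsimerman, and Zhao \cite{BSTTTZ}.
\item Other thin families of cubic fields have been treated by fixing the first coefficient of the form
(Bhargava, Hanke, and Shankar \cite{BHS}) or both outer coefficients (Shankar, Siad, and Swaminathan
\cite{SSS}). For sums of \eqref{eqn_ct}, compare the lower bound of Loughran and Paterson \cite{LP}
for cyclic resolvents, and the count in \cite{Sext}, in which $k$ runs through all noncyclic cubic fields.
\item Selmer groups have bounded average size in the family of all elliptic curves \cite{BS}, in various families
with at least two parameters \cite{BHo}, and in various families of twists, for example \cite{ABS, KPS}.
The known bounds for average ranks in general one-parameter families, such as \cite{FP}, assume GRH and BSD.
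\item We do not determine the limits of the averages in Theorems \ref{thm_main} and \ref{thm_selmer},
or prove that they exist.
\end{itemize}
\end{remarks}

As in \cite{BSTTTZ}, we first use Minkowski's theorem to represent each $2$-torsion class by a small
element of square norm. We view this element as a binary quadratic form $q$, with coefficients
$O(R^{2/3})$, such that $\Res(F_t,q)$ is a square. The main point is then to fix $q$ and let $t$ vary.
There are $O(R^2)$ forms $q$, no more than there are fields. For each of them
\begin{equation}\label{eqn_conic}
\Res(F_t,q)=m^2
\end{equation}
is a \emph{conic} in $(t_1,t_2,m)$, and its discriminant is typically just large enough to leave $O(R^\eps)$ points in
our range. Removing the factor $R^\eps$, as both applications require, takes two more observations.
First, the square condition holds at each prime ideal and not only for the norm, which eliminates one
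of the three local families of points on \eqref{eqn_conic}. Second, $\Res(F_t,q)$ has odd degree in $q$, so that
the other two families exist only half of the time.
\\
\\
{\bf Outline of the paper.}
In Section \ref{sec_param} we pass from ideal classes to the forms $q$. In Section \ref{sec_conics} we
count points on \eqref{eqn_conic} by covering them with lattices, following Heath-Brown \cite{HB}. In
Section \ref{sec_weights} we average the number of lattices by the method of Shiu \cite{Shiu};
local solubility is put to a similar use in \cite{BHB}. The three theorems are proved in
Sections \ref{sec_main}, \ref{sec_count}, and \ref{sec_selmer}, and Section \ref{sec_examples} gives examples.

\section{The Parametrization of $2$-Torsion Classes}\label{sec_param}

For a form or vector $g$, we write $|g|$ for the largest absolute value of its coefficients. We put
$\xi\wedge\xi'=\xi_1\xi_2'-\xi_2\xi_1'$, and $\omega(n)$ is the number of primes dividing $n$.

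Let $W$ be the Jacobian determinant of $F_1$ and $F_2$. It is a nonzero binary quartic form, and it
vanishes at every multiple root of every $F_t$. Fix a finite set $S$ of primes containing $2$, $3$, and
those dividing $\Res(F_1,F_2)$ or the content of $W$. The content of each $F_t$ divides $\Res(F_1,F_2)$.

A binary quadratic form $q$ factors over an algebraically closed field as
$q(z)=(\xi\wedge z)(\xi'\wedge z)$. Its discriminant is $\delta(q)=(\xi\wedge\xi')^2$. We set
\begin{gather*}
G_q(t)=\Res(F_t,q)=F_t(\xi)F_t(\xi')\;,\\
\Delta(q)=\frac{F_1(\xi)F_2(\xi')-F_2(\xi)F_1(\xi')}{\xi\wedge\xi'}\;,\qquad P(q)=\delta(q)\Delta(q)\;.
\end{gather*}
Thus $G_q$ is a binary quadratic form in $t$ whose coefficients are cubic forms in the coefficients of $q$.
Since $\Delta$ is a symmetric polynomial of bidegree $(2,2)$ in $\xi$ and $\xi'$, it is an integral quadratic form in the
coefficients of $q$.

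\begin{lemma}\label{lem_forms}\hfill
\begin{enumerate}
\item We have $\Disc(G_q)=\delta(q)\Delta(q)^2$, and the ternary quartic form $P$ is squarefree over $\overline\Q$.
\item We have $|G_q|\asymp|q|^3$. If $q$ is integral and primitive, then the content of $G_q$ is bounded and
has no prime factor outside $S$.
\end{enumerate}
\end{lemma}

\begin{proof} (1). The formula follows from the factorization of $G_q$. Choose a basis $F,F'$ of the
pencil with $F$ separable, and let $\xi,\xi'$ be distinct roots of $F$. At this point
$F(\xi)F'(\xi')-F'(\xi)F(\xi')$ has a simple zero as a function of $\xi$, because $F'(\xi')\ne0$.
So $\Delta$ has a nonsingular zero at which $\delta\ne0$. Hence $\Delta$ is neither a square nor a multiple
of the irreducible form $\delta$.

(2). Over any field in which $\Res(F_1,F_2)\ne0$, both linear factors of $G_q$ are nonzero when $q\ne0$.
So the three coefficients of $G_q$ have no common nontrivial zero over $\mathbb{C}$, or over $\overline\F_p$ for
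$p\notin S$. The assertions follow from the Nullstellensatz.
\end{proof}

We recall some standard facts, for which see \cite{Wood}. Let $F=a_0x^3+a_1x^2y+a_2xy^2+a_3y^3$ be primitive and
irreducible, with $F(\theta,1)=0$. The order attached to $F$ is
$\OO=\langle1,a_0\theta,a_0\theta^2+a_1\theta\rangle$, and its spectrum is the subscheme $F=0$ of $\PP^1_\Z$.
The line bundle of degree one restricts to the invertible ideal $J=\OO+\theta\OO$. We have
$$J=\langle1,\theta,a_0\theta^2\rangle\;,\qquad J^2=\langle1,\theta,\theta^2\rangle\;,\qquad \N(J)=1/|a_0|\;.$$
An integral quadratic form $q$ cuts out the ideal $q(\theta,1)J^{-2}$ of $\OO$. We apply all this with $F$ the
primitive part of $F_t$.

\begin{definition} An \emph{even triple} $(t,q,\m)$ consists of a $t$ with $F_t$ irreducible, a nonzero
integral binary quadratic form $q$ with $q(\theta,1)$ totally positive, and an invertible ideal
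$\m\subseteq\OO_t$ with $\m^2=q(\theta,1)J^{-2}$. It \emph{represents} the class of $\m J$ in $\Pic(\OO_t)[2]$.
\end{definition}

\begin{proposition}\label{prop_mink} At least one eighth of the classes in $\Pic(\OO_t)[2]$ are represented by
even triples with $|q|\ll|t|^{2/3}$.
\end{proposition}

\begin{proof} The classes $[I]$ for which $\alpha I^2=\OO_t$ with $\alpha$ totally positive form a subgroup of
index at most $8$. Take such a class.

One of the values $F(1,j)$, $0\le j\le3$, has absolute value $\gg|F|$. Our definitions are equivariant under
$\mathrm{SL}_2(\Z)$, so after one of four fixed substitutions we may assume that $|a_0|\gg|F|$. Then the
multiplication table of $k_t\otimes\R$ in the basis $1,\theta,\theta^2$ has bounded entries. We measure lengths
and volumes in this basis.

Write $\alpha=\beta^2$ with $\beta\in k_t\otimes\R$. The lattice $\beta IJ$ has covolume
$$|\N(\beta)|\,\N(I)\,[J^2:J]=|a_0|\;.$$
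By Minkowski's theorem there is a nonzero $v\in IJ$ with $|\beta v|\le|a_0|^{1/3}$. The element
$\alpha v^2=(\beta v)^2$ lies in $J^2$, so it equals $q(\theta,1)$ for an integral form $q$ with
$|q|\ll|a_0|^{2/3}$. Take $\m=v(IJ)^{-1}$.
\end{proof}

\begin{lemma}\label{lem_even} Let $(t,\kappa q,\m)$ be an even triple, with $\kappa\ge1$ an integer and $q$ primitive.
\begin{enumerate}
\item The integer $\kappa G_q(t)$ is a nonzero square.
\item Suppose that $p\notin S$, that $p\nmid\delta(q)$, and that $v_p(\kappa)$ is even. Choose $\xi,\xi'$ to be primitive
vectors over the unramified quadratic extension of $\Z_p$. Then $v_p(F_t(\xi))$ and $v_p(F_t(\xi'))$ are both even.
\item If $\delta(q)\ne0$, the number of $\m$ for given $t,\kappa,q$ is $O(8^r)$, where $r$ is the number of
primes with $p^2\mid\kappa^2\delta(q)$.
\end{enumerate}
\end{lemma}

\begin{proof} (1). We have $\Res(F,\kappa q)=a_0^2\,\N(\kappa q(\theta,1))=\N(\m)^2$, and this differs from
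$\kappa G_q(t)$ by a square factor.

For the other parts, let $A$ be the local ring of $\PP^1_\Z$ at a closed point of $F=0$ above $p$, and let
$\M$ be its maximal ideal. We dehomogenize all forms. Locally $\m$ has a generator $\mu$, and
$\kappa q$ is a unit times $\mu^2$ in $A/(F)$.

(2). The length of $A/(F,\kappa q)$ is twice that of $A/(F,\mu)$. Length is additive for products of
non-zero-divisors and $v_p(\kappa)$ is even, so $A/(F,q)$ has even length. At the reduction of $\xi$, the ring
$A/(q)$ is a discrete valuation ring with uniformizer $p$, and this length is $v_p(F_t(\xi))$. The same holds for $\xi'$.

(3). If $\mu$ is a unit, or if $A/(F)$ is a discrete valuation ring, then $\m^2$ determines $\m$ at this
point. Otherwise $F\in\M^2$ and $\mu\in\M$, so that $\kappa q\in\M^2$. The point is then a multiple root of a
cubic modulo $p$, so it is rational over $\F_p$ and we may take $\M=(p,x)$. Writing
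$\kappa q=q_0x^2+q_1x+q_2$, we find that $p\mid q_1$ and $p^2\mid q_2$. Hence $p^2\mid\kappa^2\delta(q)$.

At such a prime, two choices of $\m\otimes\Z_p$ differ by a $2$-torsion element of the finite group
$(\Z_{k_t}\otimes\Z_p)^*/(\OO_t\otimes\Z_p)^*$. The number of these is at most the number of square classes in
$(\Z_{k_t}\otimes\Z_p)^*$. This is at most $8$ for odd $p$, and at most $64$ for $p=2$.
\end{proof}

\begin{lemma}\label{lem_ideal} Let $i(t)$ be the number of invertible ideals whose square is $\OO_t$. Then
$\sum_{t\in\TT(R)}i(t)\ll R^2$.
\end{lemma}

\begin{proof} Let $n_t$ be the product of the primes outside $S$ at which $\OO_t$ is not maximal. By the last
paragraph of the previous proof, $i(t)\ll8^{\omega(n_t)}$. Since $n_t^2\mid\Disc(F_t)$ we have $n_t\ll R^2$.
The product $n$ of the smallest $\lfloor\omega(n_t)/2\rfloor$ primes of $n_t$ therefore satisfies $n\ll R$ and
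$i(t)\ll64^{\omega(n)}$.

If $p\mid n_t$, then $F_t\in\M^2$ at one of the at most four roots of $W$ in $\PP^1(\F_p)$. So $p^2\mid F_t(\xi)$
for a fixed lift $\xi$ of this root, a condition which defines a lattice of index $p^2$. A sublattice of
$\Z^2$ of index $n^2$ contains $O(R^2/n^2+1)$ primitive vectors with $|t|\le R$. The sum is thus
$\ll\sum_{n\ll R}256^{\omega(n)}(R^2/n^2+1)\ll R^2$.
\end{proof}

\section{Counting Points on the Conics}\label{sec_conics}

We begin with two general lemmas. The first uses the classical argument of Jarn\'ik for convex curves.

\begin{lemma}\label{lem_polygon} Let $\Lambda\subset\R^3$ be a lattice, and let $\Pi$ be a parallelepiped centered at the
origin. On any nonsingular conic in $\PP^2(\R)$, the number of points represented by a vector of $\Lambda\cap\Pi$ is
$\ll1+(\vol\Pi/\det\Lambda)^{1/3}$, with an absolute implied constant.
\end{lemma}

\begin{proof} We may assume that $\Pi=[-1,1]^3$, and consider only vectors whose third coordinate is the largest in
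absolute value. Dividing by this coordinate gives points of $[-1,1]^2$ on an affine conic, which has at most two
branches. Suppose that $N\ge3$ distinct such points lie on one branch. They are the vertices of a convex polygon of perimeter
at most $8$, whose exterior angles add up to $2\pi$. At some vertex, both sides and the exterior angle are $O(1/N)$.
This vertex and its two neighbors span a triangle of nonzero area $O(N^{-3})$. The three corresponding lattice vectors
have nonzero determinant $O(N^{-3})$, so $\det\Lambda\ll N^{-3}$.
\end{proof}

\begin{lemma}\label{lem_cover} Let $G$ be a primitive integral binary quadratic form of discriminant $D\ne0$, and let
$n\ge1$ be squarefree. Consider the equation $G(t)=nm^2$.
\begin{enumerate}
\item Let $b=v_p(D)$. The solutions in $\Z_p^3$ lie in at most $4\lceil b/2\rceil+1$ lattices, each of index at
least $p^b$ (at least $2^{b-2}$ if $p=2$).
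\item Suppose that $p$ is odd and $b\ge1$, so that the nonzero values of $nG$ modulo $p$ have a common Legendre symbol
$\chi$ when $p\nmid n$. In that case the solutions with $p\nmid G(t)$ lie in $1+\chi$ lattices of index $p^b$.
\item The real solutions with $|t|\le R$ lie in $O(\log(2+|G|^2/|D|))$ parallelepipeds centered at the origin,
each of volume $O(|D|R^3|G|^{-3/2})$.
\end{enumerate}
\end{lemma}

\begin{proof} (1). After a change of basis, $G=At_1^2+Bt_1t_2+Ct_2^2$ with $p\nmid A$. In the variables
$(x_1,x_2,x_3)=(2At_1+Bt_2,\,t_2,\,2m)$ the equation is
$$x_1^2-Dx_2^2=Anx_3^2\;.$$
This substitution has determinant $4A$, so it suffices to find lattices of index $p^b$ in the $x_j$.
Put $i=v_p(x_1)$. If $2i\ge b$, then $v_p(x_1)\ge\lceil b/2\rceil$ and $v_p(x_3)\ge\lfloor b/2\rfloor$, which is one such
lattice. If $2i<b$, the left side has valuation $2i$, so $p\nmid n$ and $v_p(x_3)=i$. Then
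$$p^i\mid x_1\;,\qquad x_3\equiv rx_1\pmod{p^{b-i}}\;,$$
where $r$ is one of the at most four roots of $Anr^2\equiv1\pmod{p^{b-2i}}$.

(2). Here $i=0$, and the number of roots $r$ is $1+\big(\frac{An}p\big)$.

(3). After a rotation $G=g_1y_1^2+g_2y_2^2$ with $|g_1|\ge|g_2|$ and $|y_j|\le2R$. Then $|g_1|\asymp|G|$ and
$\eta:=|g_2/g_1|\asymp|D|/|G|^2$. Put $y_3=m\sqrt{n/|g_1|}$ and $U_0=2R\sqrt\eta$. The equation implies that
$|y_3^2-y_1^2|\le U_0^2$. If $|y_1|\le U_0$, then $|y_3|\le2U_0$. If $U<|y_1|\le2U$ with $U=2^jU_0$, then
$|y_3\mp y_1|\le U_0^2/U$ for one choice of sign. This gives $O(\log(2/\eta))$ centered parallelepipeds of
volume $O(\eta R^3)$ in the $y_j$, and hence of volume $O(\eta R^3|G|^{1/2})$ in $(t,m)$.
\end{proof}

Suppose that $p\notin S$ and $v_p(P(q))=1$. By Lemma \ref{lem_forms}, $G_q$ has rank one modulo $p$, and we denote
by $\chi_p(q)$ the Legendre symbol of its nonzero values. Since $G_q$ is cubic in $q$, we have
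\begin{equation}\label{eqn_odd}
\chi_p(uq)=\Big(\frac up\Big)\chi_p(q)\qquad(u\in\Z_p^*)\;.
\end{equation}

\begin{definition}\label{def_rho} For $\kappa\ge1$ and $P(q)\ne0$, put $v=v_p(P(q))$ and
$$\rho_{\kappa,p}(q)=\begin{cases}
1&\text{\quad if $v=0$\;,}\\
1+\chi_p(\kappa q)&\text{\quad if $v=1$, $p\notin S$, and $p\nmid\kappa$\;,}\\
40v&\text{\quad otherwise\;.}\end{cases}$$
We set $\rho_\kappa(q)=\prod_p\rho_{\kappa,p}(q)$ and $\ell(q)=\log(2+|q|^4/|P(q)|)$.
\end{definition}

\begin{proposition}\label{prop_fiber} Let $q$ be primitive with $P(q)\ne0$, and let $\kappa\ge1$. The number of even
triples $(t,\kappa q,\m)$ with $|t|\le R$ is
$$\ll8^{\omega(\kappa)}\rho_\kappa(q)\,\ell(q)\,\big(1+R|q|^{-3/2}\big)\;.$$
\end{proposition}

\begin{proof} Write $G_q=gG$ with $g\ge1$ and $G$ primitive of discriminant $D$, and let $n$ be the squarefree part of
$\kappa g$. By Lemma \ref{lem_even} (1) we have $G(t)=nm^2$ for an integer $m$. With $v=v_p(P(q))$ we have
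$v_p(D)\le2v$, so Lemma \ref{lem_cover} (1) uses at most $4v+1$ lattices at $p$.

We claim that $p\nmid G(t)$ in the second case of Definition \ref{def_rho}. Suppose first that $p\mid\delta(q)$.
Then $v_p(D)=1$, so $v_p(G(t))\le1$ for primitive $t$, and this valuation is even because $p\nmid n$.
Suppose next that $p\mid\Delta(q)$, and consider the linear map $t\mapsto(F_t(\xi),F_t(\xi'))$. Its determinant has
valuation $1$, and neither row vanishes modulo $p$. The rows are therefore proportional modulo $p$, and
$p\mid G(t)$ would force both $F_t(\xi)$ and $F_t(\xi')$ to be divisible by $p$. By Lemma \ref{lem_even} (2) both
would be divisible by $p^2$, so that $p\mid t$. This proves the claim, and Lemma \ref{lem_cover} (2) leaves only
$1+\chi_p(\kappa q)$ lattices at such a prime.

Choosing one lattice at each prime gives a sublattice of $\Z^3$ of index at least $|D|/4$. By Lemma \ref{lem_polygon},
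it has $O(1+R|G|^{-1/2})$ points of the conic in each parallelepiped of Lemma \ref{lem_cover} (3). Here
$|G|\asymp|q|^3$ and $|D|\gg P(q)^2/|q|^2$, so there are $O(\ell(q))$ parallelepipeds. Finally, by
Lemma \ref{lem_even} (3), the choice of $\m$ costs a factor $8$ at each prime with $p\mid\kappa$ or $v\ge2$,
and $8(4v+1)\le40v$.
\end{proof}

\section{Study of the Weights $\rho_\kappa$}\label{sec_weights}

Give $\Z_p^3$ the Haar measure of total mass $1$. Let $\pi_p$ be the measure of the set where $p\mid P$. Let
$h$ be the multiplicative function such that, for $v\ge1$, $h(p^v)$ is the integral of $\rho_{\kappa,p}$ over the
set where $v_p(P)=v$.

We have $\pi_p\ll1/p$. The set where $p^2\mid P$ has measure $O(p^{-2})$, because $P$ is squarefree. The set where
$p^v\mid P$ has measure $O(p^{-v/4})$: after a change of basis $P$ has a nonzero pure fourth power term, and we factor $P$ as a
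polynomial in that variable. In the same way, the subset of a fixed real cube where $|P|\le\eta$ has volume
$O(\eta^{1/4})$. Consequently
\begin{equation}\label{eqn_h}
h(p)\ll\frac1p\;,\qquad h(p^v)\ll v\min(p^{-2},p^{-v/4})\quad(v\ge2)\;.
\end{equation}
Most importantly, \eqref{eqn_odd} shows that $\chi_p$ integrates to zero, so that
\begin{equation}\label{eqn_key}
h(p)\le\pi_p\qquad(p\notin S,\ p\nmid\kappa)\;.
\end{equation}
Fix $\lambda>0$. If $0\le\sigma\le1/16$ and $w^\sigma\le e^\lambda$, it follows that
\begin{equation}\label{eqn_prod}
\prod_{p\le w}\Big(1-\pi_p+\sum_{v\ge1}h(p^v)p^{v\sigma}\Big)\ll_\lambda\kappa^\eps\;.
\end{equation}
Indeed the terms with $v\ge2$ add up to $O(p^{-3/2})$, and
$\sum_{p\le w}h(p)(p^\sigma-1)\ll_\lambda\sigma\log w\le\lambda$.

\begin{proposition}\label{prop_mean} Let $\mathcal{C}$ be a cube of side $H\ge Q^{1/2}$, with edges parallel to the axes,
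contained in $\{|q|\le3Q\}$. Then
$$\sum_{q\in\mathcal{C}\cap\Z^3,\ P(q)\ne0}\rho_\kappa(q)\ll\kappa^\eps H^3\;.$$
\end{proposition}

\begin{proof} Put $z=H^{1/10}$, which we may assume to be large. List the prime powers exactly dividing $P(q)$ in
increasing order of the primes. Write $|P(q)|=de$, where $d$ is the longest initial product not exceeding $z^2$.
Let $y$ be the least prime factor of $e$, with $y=\infty$ if $e=1$. Put $j=0$ if $y>z$, and otherwise define $j\ge1$ by
$z^{1/(j+1)}<y\le z^{1/j}$. Since $|P(q)|\ll z^{80}$, the number $e$ has $O(j+1)$ prime factors, counted with multiplicity.
Thus $\prod_{p\mid e}\rho_{\kappa,p}(q)\le A^{j+1}$ for a constant $A\ge1$.

For given $d$, the conditions $v_p(P(q))=v_p(d)$ for $p\mid d$, and the weights at these primes, depend only on
$q$ modulo $d^2$. We have $H/d^2\ge z^6$. Applying Selberg's upper bound sieve in each residue class, we find that the
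$q$ with given $d$ and $j$ contribute
\begin{equation}\label{eqn_sieve}
\ll A^jH^3h(d)\prod_{p\le z^{1/(j+1)},\ p\nmid d}(1-\pi_p)\;.
\end{equation}
Put $\lambda=\log(2A)$, and fix $y_0\ge e^{16\lambda}$ so large that $\pi_p\le1/2$ for $p\ge\sqrt{y_0}$. There are three cases.

\begin{itemize}
\item Suppose that $j=0$. At the cost of a bounded factor we may extend the product in \eqref{eqn_sieve} to $p\le z^2$.
The sum over $d\le z^2$ is then $O(\kappa^\eps H^3)$, by \eqref{eqn_prod} with $\sigma=0$.

\item Suppose that $j\ge1$, $d>z$, and $y>y_0$. All primes of $d$ are at most $w=z^{1/j}$, and we may again extend the
product, this time to $p\le w$. Put $\sigma=\lambda/\log w\le1/16$, and insert the factor
$(d/z)^\sigma=(2A)^{-j}d^\sigma\ge1$. By \eqref{eqn_prod} the sum over $d$ is $O(2^{-j}\kappa^\eps H^3)$, and we sum over $j$.

\item Suppose that $j\ge1$, and that $d\le z$ or $y\le y_0$. If $d\le z$, then $y\le z$ but the power of $y$ dividing $P(q)$ exceeds $z$.
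If $d>z$, then $d$ is composed of primes less than $y_0$. In either case $p^v\mid P(q)$ for some $p\le z$ and $v\ge2$ with
$p^v>z^{1/y_0}$. The least such $v$ satisfies $p^v\le z^2$, so the number of these $q$ is
$$\ll H^3\sum_p\min\big(p^{-2},z^{-1/(4y_0)}\big)\ll H^3z^{-1/(8y_0)}\;.$$
Since $\rho_\kappa(q)\ll z^\eps$ by the divisor bound, their contribution is $O(H^3)$.\qedhere
\end{itemize}
\end{proof}

\begin{corollary}\label{cor_mean} The sum of $\rho_\kappa(q)\ell(q)$ over the integral $q$ with $Q/2<|q|\le Q$ and $P(q)\ne0$ is
$O(\kappa^\eps Q^3)$.
\end{corollary}

\begin{proof} Let $V_j$ be the real set where $|q|\le Q$ and $|P(q)|\le2^{-j}Q^4$. We have
$\ell(q)\ll1+\#\{j\ge1:q\in V_j\}$, and only $j\ll\log2Q$ can occur. For $2^j\le Q^{1/2}$, cover $V_j$ by cubes of side
$2^{-j}Q$ from a grid. On these cubes $|P|\ll2^{-j}Q^4$, so their total volume is $O(2^{-j/4}Q^3)$. By
Proposition \ref{prop_mean} the sum of $\rho_\kappa$ over $V_j$ is $O(2^{-j/4}\kappa^\eps Q^3)$. Since the $V_j$ decrease,
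each larger $j$ contributes $O(\kappa^\eps Q^{3-1/8})$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

The first inequality holds because $\Cl(k_t)$ is a quotient of the finite abelian group $\Pic(\OO_t)$. By
Proposition \ref{prop_mink}, it remains to count the classes represented by even triples $(t,\kappa q,\m)$ with
$|t|\le R$, $q$ primitive, and $\kappa|q|\ll R^{2/3}$.

\subsection{The case $P(q)\ne0$}
Let $Q$ run through powers of $2$. By Proposition \ref{prop_fiber} and Corollary \ref{cor_mean}, the number of triples is
$$\ll\sum_{\kappa\ge1}\kappa^\eps\sum_{Q\ll R^{2/3}/\kappa}\big(Q^3+RQ^{3/2}\big)
\ll R^2\sum_{\kappa\ge1}\kappa^{-3/2+\eps}\ll R^2\;.$$

\subsection{The case $\delta(q)=0$}
Here $q=\pm l^2$ for an integral linear form $l$, and Lemma \ref{lem_even} (1) shows that $\pm\kappa$ is a square. Hence
$\kappa q(\theta,1)=\gamma^2$ with $\gamma\in k_t$, and the class represented contains the ideal $\gamma^{-1}\m J$, whose
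square is $\OO_t$. By Lemma \ref{lem_ideal} there are $O(R^2)$ such classes in all.

\subsection{The case $\Delta(q)=0$, $\delta(q)\ne0$}
The forms $F_1$ and $F_2$ are now linearly dependent modulo $q$. So $F_u=ql$ for some $u\in\PP^1(\Q)$ and some integral
linear form $l$ of bounded content. The root $\zeta\in\PP^1(\Q)$ of $l$ determines $u=\phi(\zeta)$, and hence $\pm q$.
Moreover
$$|u|\asymp|\zeta|^3\;,\qquad|q|\asymp|\zeta|^2\;,\qquad\text{and so}\qquad|u|\ll R\;.$$
Choose $u'\in\Z^2$ with $u\wedge u'=1$. At either root $\xi$ of $q$ we have $F_t(\xi)=(u\wedge t)F_{u'}(\xi)$. If
$p\notin S$ and $\xi$ is scaled to be primitive at a prime above $p$, then $F_{u'}(\xi)$ is a unit there.

By Lemma \ref{lem_even} (1), $v_p(\kappa)$ is therefore even for all $p\notin S$. This leaves
$O(R^{1/3}/|\zeta|)$ values of $\kappa$. By Lemma \ref{lem_even} (2), $u\wedge t$ is a square times a divisor of
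$\delta(q)\prod_{p\in S}p$. As $|u\wedge t|\le2R|u|$, it takes $O(R^{1/2+\eps}|u|^{1/2})$ values, and each value is taken by
$O(R/|u|)$ points $t$. There are $O(R^\eps)$ choices of $\m$. The number of triples is thus
$$\ll R^{11/6+\eps}\sum_{\zeta\in\PP^1(\Q)}|\zeta|^{-5/2}\ll R^{11/6+\eps}\;,$$
and Theorem \ref{thm_main} follows.\qed

\section{Proof of Theorem \ref{thm_count}}\label{sec_count}

\subsection{Partial sums of the Euler products}
Let $R\ge2$, and let $M$ be either $k_t$ or a field in $\LL_2(k_t)$, with $t\in\TT(R)$. Then $|\Disc(M)|\ll R^4$. Let $A_M(B)$ be
the sum of the coefficients of $n^{-s}$ in $D_M(s)$ over $n\le B$, and let $r_M$ be the residue of $D_M(s)$ at $s=1$.
The coefficients are $O(\tau_3(n))$, so
\begin{equation}\label{eqn_triv}
A_M(B)\ll B\log^22B\;.
\end{equation}
Put $Z_M(s)=\zeta_M(s)/\zeta(s)$. A comparison of Euler factors gives $D_M=\zeta Z_MY_M$ for cubic $M$ and $D_M=Z_MY_M$ for
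quartic $M$, where $Y_M$ is holomorphic for $\Re s\ge9/10$ and satisfies there
$$\log|Y_M(s)|\le O\Big(1+\sum_{p\mid\Disc(M)}p^{-9/10}\Big)=O\big((\log R)^{1/8}\big)\;.$$
The Artin $L$-function $Z_M$ is a product of two nontrivial Dirichlet $L$-functions when $M$ is cyclic. Otherwise its representation is irreducible and
induced from a character of a quadratic or cubic field, so $Z_M$ is the $L$-function of a cuspidal representation of $\mathrm{GL}_2$ or
$\mathrm{GL}_3$ over $\Q$ (see \cite{JPSS} for the cubic case). In particular $r_M=0$ for quartic $M$.

We use the following form of the density theorem of Kowalski and Michel \cite[Theorem 2]{KM}. Take a set of $R^{O(1)}$ cuspidal
representations of $\mathrm{GL}_n/\Q$, with conductors $R^{O(1)}$, which satisfy the Ramanujan conjecture and have a common gamma factor.
Then for $0<\eta\le1/4$ and $T\ge2$, their $L$-functions have in total $O(T^{O(1)}R^{O(\eta)})$ zeros with
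$\Re s\ge1-\eta$ and $|\Im s|\le T$.

\begin{lemma}\label{lem_perron} Put $B_0=\exp((\log R)^{1/4})$.
\begin{enumerate}
\item We always have $r_M\ll\log^2R$, and $A_M(B)=r_MB+O(B\log^2R)$ for all $B\ge1$.
\item For all $t\in\TT(R)$ with $O(R^{15/8})$ exceptions, and all $B\ge B_0$, we have
$A_{k_t}(B)=r_{k_t}B+O(B/\log R)$. Likewise $A_L(B)\ll B/\log R$ for all $B\ge B_0$ and all pairs $(t,L)$ with $t\in\TT(R)$ and $L\in\LL_2(k_t)$,
with $O(R^{15/8})$ exceptional pairs.
\end{enumerate}
\end{lemma}

\begin{proof} (1). Perron's formula and the convexity bound give $A_M(B)=r_MB+O(R^{c_1}B^{1-c_2})$ for some $c_1,c_2>0$.
This error is $O(B/R)$ once $B\ge R^{c_3}$, for a suitable $c_3$. Taking $B=R^{c_3}$ and using \eqref{eqn_triv} bounds $r_M$, and then
\eqref{eqn_triv} covers smaller $B$.

(2). We may assume that $B\le R^{c_3}$ and that $R$ is large. Put $T=\exp((\log R)^{1/5})$. There are $O(R^2)$ fields $M$ by
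Theorem \ref{thm_main}, and finitely many gamma factors. So if $\eta$ is a small enough constant, then for all but $O(R^{1/4})$ fields $M$
the function $Z_M$ has no zero with $\Re s\ge1-\eta$ and $|\Im s|\le2T$.

For such a zero-free $Z_M$, the Borel--Carath\'eodory inequality gives $\log Z_M(s)\ll\log R$ for $\Re s\ge1-\eta/2$ and $|\Im s|\le3T/2$.
Hadamard's three circles theorem improves this to $O((\log R)^{1/8})$ for $\Re s\ge1-\eta'$ and $|\Im s|\le T$, where $\eta'>0$ is
a smaller constant. Perron's formula truncated at height $T$ now gives
$$A_M(B)-r_MB\ll\big(B^{1-\eta'}T+BT^{-1/2}\big)\exp\big(O((\log R)^{1/8})\big)\ll B/\log R\;.$$

It remains to show that a given cubic field $k$ is isomorphic to $k_t$ for only $O(R^{3/2}\log R)$ values of $t\in\TT(R)$.
Let $p\notin S$ split in the constant field of the Galois closure of $\phi$. The geometric monodromy group of $\phi$ contains a $3$-cycle, so
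by the Chebotarev theorem over $\F_p(t)$, each of the factorization types $(111)$ and $(3)$ occurs for $\gg p$ values of $t$ modulo $p$
when $p$ is large. At least one of these types is incompatible with $k_t\simeq k$. For fixed $t_2\ne0$, the large sieve
with the primes $p\le R^{1/2}$ of this kind not dividing $t_2$ leaves $O(R^{1/2}\log R)$ values of $t_1$.
\end{proof}

\subsection{The average of the residues}
Put $c(k)=2^{-r_2(k)}r_k/a(k)$.

\begin{lemma}\label{lem_residue} With $c$ as in Theorem \ref{thm_count}, we have $\sum_{t\in\TT(R)}c(k_t)\sim cR^2$.
\end{lemma}

\begin{proof} By the quantitative form of Hilbert's irreducibility theorem, $a(k_t)=a$ for all but $O(R^{3/2+\eps})$ values of $t$. Take $B=B_0$, and
let $d_t(n)$ be the coefficients of $D_{k_t}$. By Lemma \ref{lem_perron} the sum is
$$\frac1{aB}\sum_{n\le B}\ \sum_{t\in\TT(R)}2^{-r_2(k_t)}d_t(n)+o(R^2)\;.$$
The number $d_t(n)$ depends only on the algebras $k_t\otimes\Q_p$ for $p\mid n$. By Hensel's lemma, such an algebra is determined by
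$t$ modulo $p^j$ once $j>2v_p(\Disc(F_t))$. For each $p\mid n$ take the least $j$ with $p^j\ge B^{20}$. The product of these moduli is
$R^{o(1)}$. The residue classes which fail to determine $d_t(n)$ have total density $O(\omega(n)B^{-5/2})$, since
$\Disc(F_t)$ is a nonzero quartic form. Counting primitive vectors in the residue classes, we find that the inner sum is
$$\frac3{\pi^2}\nu_\infty R^2\big(\bar d(n)+O(1/B)\big)\;,$$
where $\bar d$ is multiplicative and $\bar d(p^j)$ is the mean of $d_t(p^j)$ over primitive $t\in\Z_p^2$.

For $p\notin S$, each point of $\PP^1(\F_p)$ is a root of exactly one member of the pencil, and at most four members are
inseparable. Hence $\bar d(p)=1+O(1/p)$, while $\bar d(p^j)=0$ for $j\ge2$. So $\bar d$ has mean value
$\prod_p(1-1/p)\nu_p$, and this product converges to a positive number.
\end{proof}

\subsection{Summing over the pencil}
Let $N_k(B)$ be the number of $K\in\FF(k)$ with $f(K)\le B$. We must sum $N_{k_t}(X/|t|^2)$ over $|t|\le X^{1/2}$.
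Consider a range $R/2<|t|\le R$, with $R\ge2$ a power of $2$ (the first range is taken to include $|t|=1$), and put $B=X/R^2$.
By \eqref{eqn_l2} and Theorem \ref{thm_main}, the formulas \eqref{eqn_ct} for this range contain $O(R^2)$ Euler products in all.

There are $O((\log X)^{1/4})$ ranges with $B<\exp((\log X)^{1/4})$. By \eqref{eqn_triv}, each of them contributes
$O(X(\log X)^{1/2})$. In every other range Lemma \ref{lem_perron} gives
$$\sum_tN_{k_t}(X/|t|^2)=X\sum_t\frac{c(k_t)}{|t|^2}+O\Big(\frac X{\log R}\Big)\;.$$
These errors add up to $O(X\log\log X)$, and these ranges extend to $|t|=X^{1/2-o(1)}$. By Lemma \ref{lem_residue} and partial summation,
the main terms add up to $(c+o(1))X\log X$.\qed

\section{Results for Selmer Groups}\label{sec_selmer}

We now prove Theorem \ref{thm_selmer}. Choose an equation
$$E_t:\ y^2=h_t(x)=x^3+A(t)x+B(t)\;,$$
minimal at every point of $\PP^1_\Q$, where $A$ and $B$ are integral binary forms of degrees $4e$ and $6e$.
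Let $C\to\PP^1$ be the normalization of the triple cover $h_t(x)=0$. The local monodromy on $E[2]$ is a transposition at the $n_1$
multiplicative fibers and has order three at the $n_2$ additive ones. Torsion sections inject into the product of the component groups
\cite[Section 7]{SS}, and these have odd order, so $C$ is geometrically irreducible. By the Riemann--Hurwitz formula $C$ has genus zero.
It has a rational divisor of degree three, so $C\simeq\PP^1$ over $\Q$.

The cover is therefore given by a pencil $F_t$. The function $x$ on $C$ becomes a binary form $\Theta$ of degree $6e$ with
$h_{(F_2,-F_1)}(\Theta)=0$, and $\Theta$ has integral coefficients because this equation is monic. Let $F_t$ be irreducible and
$t\wedge t'=1$. For $p\notin S$ the form $F_{t'}$ vanishes nowhere on $F_t=0$ over $\Z_p$. So $\Theta/F_{t'}^{2e}$ is a root of $h_t$, and it gives an
inclusion of orders
\begin{equation}\label{eqn_orders}
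\Z_p[x]/(h_t)\subseteq\OO_t\otimes\Z_p\;.
\end{equation}
For every $t\in\PP^1(\overline\Q)$, the cubics $h_t$ and $F_t$ have the same number of distinct roots. We enlarge $S$ so that
this remains true over $\overline\F_p$ for all $p\notin S$.

The next proposition is in the spirit of Brumer and Kramer \cite{BK} and Schaefer \cite{Sch}. By using $\OO_t$ in place of the maximal
order, we lose nothing at the primes of bad reduction.

\begin{proposition}\label{prop_selmer} If $F_t$ is irreducible, then $|\Sel_2(E_t/\Q)|\ll|\Pic(\OO_t)[2]|$.
\end{proposition}

\begin{proof} The Selmer group embeds in $k_t^*/{k_t^*}^2$, and its elements have square norm. The elements which are locally trivial at
$\infty$ and at the primes of $S$ form a subgroup of bounded index. Each $\alpha$ in this subgroup defines, through the Hilbert symbol, an
id\`ele class character of $k_t$ of order dividing $2$, and distinct $\alpha$ give distinct characters. It suffices to show that
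\begin{equation}\label{eqn_hilbert}
\prod_{\mathfrak p\mid p}(u,\alpha)_{\mathfrak p}=1\qquad\text{for all }p\notin S,\ u\in(\OO_t\otimes\Z_p)^*\;,
\end{equation}
since then the character factors through $\Pic(\OO_t)$. For $u\in\Z_p^*$ the product is $(u,\N(\alpha))_p=1$. We now distinguish cases
according to the roots of $F_t$ modulo $p$.

\begin{itemize}
\item If the roots are distinct, then $E_t$ has good reduction. So $\alpha$ has even valuation at each $\mathfrak p$, and all the symbols are trivial.
\item If there is a triple root, then $\OO_t\otimes\Z_p$ is local with residue field $\F_p$. Every unit is an element of $\Z_p^*$ times a square.
\item If there is a double root, then $\OO_t\otimes\Z_p=\Z_p\times\OO'$, with $\OO'$ local with residue field $\F_p$. Modulo squares and
$\Z_p^*$ we may take $u=(u_1,1)$, so we must show that the first component of $\alpha$ has even valuation. We have $h_t=(x-r)g(x)$ with
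$r\in\Z_p$ and $g(r)\in\Z_p^*$. Comparing idempotents in \eqref{eqn_orders} shows that the first component is the one belonging to $r$.
Up to squares, the first component of $\alpha$ is thus $1$, or $g(r)$, or $x-r$ for a point $(x,y)\in E_t(\Q_p)$ with $x\ne r$.
If $v_p(x-r)>0$, then $g(x)$ is a unit and $v_p(x-r)=2v_p(y)$. If $v_p(x-r)<0$, then $3v_p(x-r)=2v_p(y)$. In all cases the valuation is even.
\end{itemize}
This proves \eqref{eqn_hilbert}.
\end{proof}

By Proposition \ref{prop_selmer} and Theorem \ref{thm_main}, the $t\in\TT(R)$ contribute $O(R^2)$ to the sum in Theorem \ref{thm_selmer}. The remaining
$O(R^{2/3})$ smooth fibers have a rational point of order two, and descent by $2$-isogeny gives $|\Sel_2(E_t/\Q)|\ll R^\eps$ for each of them.
This proves Theorem \ref{thm_selmer}.\qed

\section{Examples}\label{sec_examples}

\subsection{Examples of pencils}
\begin{itemize}
\item For an integer $\lambda\ne0,1$, let $F_t=t_1x^2(x+\lambda y)+t_2y^2(x+y)$. Then
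$$\Disc(F_t)=-t_1t_2\big(4\lambda^3t_1^2-(\lambda^2+18\lambda-27)t_1t_2+4t_2^2\big)\;.$$
The cross-ratio of the four branch points varies with $\lambda$, so these pencils fall into infinitely many classes even over $\overline\Q$.
In each of them the quadratic resolvent of $k_t$ varies with $t$.
\item The homogeneous form $F_t=t_1(x^3-3xy^2-y^3)-t_2xy(x+y)$ of Shanks's cubic has discriminant $(9t_1^2+3t_1t_2+t_2^2)^2$.
Here $k_t$ is cyclic, and $a=3$ in Theorem \ref{thm_count}.
\end{itemize}

\subsection{Examples of elliptic surfaces}
\begin{itemize}
\item The curve $y^2+(1-t)xy-ty=x^3-tx^2$ is the universal curve with a point of order five. Its singular fibers are
$\mathrm{I}_5,\mathrm{I}_5,\mathrm{I}_1,\mathrm{I}_1$. With $t=t_1/t_2$, its pencil is the first one above with $\lambda=-1$, and a point of order
two has abscissa $-1/(\theta-1)^2$. So the $2$-Selmer groups have bounded average size, whereas the $5$-Selmer groups of these curves do not \cite{CV}.
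\item Let $E_0$ be any elliptic curve over $\Q$. Rubin and Silverberg \cite{RS} give a family $E_t$ parametrizing the curves whose
$3$-torsion is symplectically isomorphic to $E_0[3]$. Over $\overline\Q$ it is the Hesse pencil, with four fibers of type
$\mathrm{I}_3$. Hence the average rank in this family is bounded. When $E_0[3]$ is irreducible, the generic fiber has no isogeny of prime
degree over $\Q(t)$, so no descent by isogeny is available.
\item The theorem also covers the configurations $(\mathrm{I}_9,\mathrm{I}_1,\mathrm{I}_1,\mathrm{I}_1)$ and
$(\mathrm{IV}^*,\mathrm{I}_3,\mathrm{I}_1)$. The latter is that of $y^2+xy+ty=x^3$.
\end{itemize}

\end{document}
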